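\documentclass[12pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\operatornamewithlimits{\mathbb{E}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ld}{\underline{d}}
\newcommand{\eps}{\varepsilon}

\title{\bfseries Roth's theorem fails in the squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use the Tur\'an--Kubilius inequality, for primes in prescribed residue classes and at a sequence of widely separated scales, to study homogeneous equations in sets of positive density. Our first result is that the largest subset of the first $N$ squares without a three-term arithmetic progression has $(c+o(1))N$ elements, where $c>0$. This answers a question of Gyarmati and Ruzsa. Our second result is that, apart from one explicit family of conics, no irreducible homogeneous equation of degree at least two in three variables is density regular. It applies to every diagonal quadratic equation in three variables.
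\end{abstract}

\tableofcontents

\section{Introduction}

Roth \cite{Roth53} proved that every subset of $\N=\{1,2,\ldots\}$ with positive upper density contains a non-trivial three-term arithmetic progression. In \cite{GR12}, Gyarmati and Ruzsa raised the corresponding question for the squares. Let $Q(N)$ be the largest size of a subset of $\{1^2,2^2,\ldots,N^2\}$ containing no such progression.

\begin{problem}[Gyarmati--Ruzsa]\label{prob_1}
Is it true that $Q(N)=o(N)$?
\end{problem}

An affirmative answer would mean that every set of positive upper density contains a non-trivial solution of $x^2+y^2=2z^2$. Gyarmati and Ruzsa proved that $Q(N)\gg N/\sqrt{\log\log N}$, which to our knowledge is the best previous lower bound. They also conjectured that the equation is partition regular. Both questions are recorded in the survey \cite{Fra24}.

The known results on related equations point in both directions. Browning and Prendiville \cite{BP17} showed that a diagonal quadratic equation in at least five variables, whose coefficients sum to zero, has non-trivial solutions in every set of positive upper density; see \cite{CLP21} for the coloring problem. In three variables, Frantzikinakis, Klurman and Moreira \cite{FKM25} found Pythagorean pairs in every set of positive \emph{multiplicative} density. On the negative side, the squarefree numbers avoid $xz=y^2$, and Sawin \cite{Saw26} recently constructed subsets of $\{1,\ldots,N\}$ of size $\gg N$ in which no two distinct elements satisfy $a+b\mid 2ab$. His sets avoid $1/x+1/y=2/z$.

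Call a solution $(x,y,z)\in\N^3$ \emph{non-trivial} if its coordinates are not all equal, and call an equation \emph{density regular} if every set of positive upper density contains a non-trivial solution. Problem~\ref{prob_1} belongs to the following broader question.

\begin{problem}\label{prob_2}
For which homogeneous polynomials $F\in\Z[x,y,z]$ is the equation $F=0$ density regular?
\end{problem}

Our argument is related to the mechanism behind Richter's work on sums and products in dense sets \cite{Ric25}. Let $\mathcal P$ be the set of primes in a given residue class up to a given scale, and put $\mu=\sum_{p\in\mathcal P}1/p$. By the Tur\'an--Kubilius inequality, the number of primes of $\mathcal P$ dividing a typical integer is $\mu+O(\sqrt\mu)$. Richter uses this to show that a logarithmic average cannot detect a dilation by boundedly many random primes from $\mathcal P$. Repeating the argument at separated scales, he finds pairs $\{x,xy\}$ in every set of positive upper logarithmic density \cite[Corollaries 2.3--2.4 and Theorem 3.6]{Ric25}. We make a similar comparison between an integer and its dilates on the other side of its threshold: a dilation that contributes $\gg\mu$ primes from $\mathcal P$ \emph{is} detected. It turns out that nearly all dilations relating the coordinates of a solution of $x^2+y^2=2z^2$ are of this kind, and that the others are sparse enough to be deleted.

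Two ideas come from earlier work. The comparison of prime factors in residue classes modulo $8$ is due to Gyarmati and Ruzsa \cite{GR12}. The plan of restricting the number of prime factors below every threshold, and then deleting the surviving solutions, appears in \cite{Saw26}; our treatment of forms that split over $\Q$ follows that plan.

\subsection{Main results}

We write $[N]=\{1,\ldots,N\}$ and $\E_{n\in B}f(n)=|B|^{-1}\sum_{n\in B}f(n)$. The lower density of $A\subseteq\N$ is $\ld(A)=\liminf_{N\to\infty}|A\cap[N]|/N$. Our first theorem answers Problem~\ref{prob_1} in the negative.

\begin{theorem}\label{thm_1}
There is a constant $c\in(0,1)$ such that $Q(N)=(c+o(1))N$. Moreover, there is a set $A\subseteq\N$ with $\ld(A)>0$ such that $\{n^2:n\in A\}$ contains no non-trivial three-term arithmetic progression.
\end{theorem}

Our second theorem resolves Problem~\ref{prob_2} outside one family. We call $F\in\Z[x,y,z]$ \emph{exceptional} if it is a non-degenerate quadratic form with a zero in $\N^3$, and the three binary forms $F(0,y,z)$, $F(x,0,z)$, $F(x,y,0)$ are irreducible over $\Q$ and have the same splitting field. A diagonal form is never exceptional. Indeed, if it has a zero in $\N^3$ then one of these binary forms is definite and another is indefinite.

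Let $r_F(N)$ be the largest size of a subset of $[N]$ with no non-trivial solution of $F=0$. Factors of $F$ are always taken over $\Q$.

\begin{theorem}\label{thm_2}
Let $F\in\Z[x,y,z]$ be a non-constant homogeneous polynomial with no exceptional factor.
\begin{enumerate}
\item[(i)] The equation $F=0$ is density regular if and only if $F$ has a linear factor whose coefficients sum to zero.
\item[(ii)] If $F$ has no linear factor, then $r_F(N)/N$ converges to a positive limit. Furthermore, for every $\eps>0$ some set of lower density at least $1-\eps$ has a finite coloring with no monochromatic non-trivial solution.
\end{enumerate}
\end{theorem}

Part (ii) applies, for instance, to $x^2+y^2=z^2$ and to $1/x+1/y=1/z$. For $xz=y^2$, limits of this kind were studied by McNew \cite{McN15}. In many cases it is enough to constrain two of the three variables.

\begin{theorem}\label{thm_3}
Let $a,b,c$ be non-zero integers, and suppose that $ab$ is not a square or that $ac$ is a square. Then there is a set $A\subseteq\N$ with $\ld(A)>0$ such that $ax^2+by^2=cz^2$ has no solution with distinct $x,y\in A$ and $z\in\Z$.
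\end{theorem}

Taking $(a,b,c)=(1,-1,1)$ gives a set of positive lower density that never contains both a leg and the hypotenuse of an integer right triangle. So for these pairs, multiplicative density in \cite{FKM25} cannot be replaced by additive density.

\subsection{Statement of main technical results}

All three theorems come from a finiteness property of typical integers. A vector $\bs\in\N^r$ is \emph{primitive} if its coordinates have no common factor, and $|\bs|$ denotes its largest coordinate. A set $G\subseteq\N$ \emph{contains a dilate} of $\bs$ if $k\bs\in G^r$ for some $k\in\N$.

\begin{definition}
A family $\cS$ of primitive vectors in $\N^r$ is \emph{essentially finite} if for every $\eps>0$ there is a set $G\subseteq\N$ with $\ld(G)\geq1-\eps$ that contains dilates of only finitely many members of $\cS$.
\end{definition}

Let $P_1,\ldots,P_r\in\Z[m,n]$ be binary quadratic forms with discriminants $D_1,\ldots,D_r$. A pair $(m,n)\in\Z^2$ is \emph{admissible} if $\gcd(m,n)=1$ and no $P_i(m,n)$ vanishes. For such a pair put
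\[
g(m,n)=\gcd\big(P_1(m,n),\ldots,P_r(m,n)\big),\qquad
\bs(m,n)=\frac{\big(|P_1(m,n)|,\ldots,|P_r(m,n)|\big)}{g(m,n)}.
\]
Let $\cS(P_1,\ldots,P_r)$ be the family of all these vectors. Zeros of binary forms are regarded as points of the projective line $\mathbf P^1$.

\begin{theorem}\label{thm_forms}
The family $\cS(P_1,\ldots,P_r)$ is essentially finite in each of the following cases.
\begin{itemize}
\item[\textup{(I)}] $r=2$, and $D_1D_2$ is non-zero and not a square.
\item[\textup{(II)}] $r=2$, both $D_1$ and $D_2$ are non-zero squares, and $P_1,P_2$ have no common zero.
\item[\textup{(III)}] $r=3$, and $P_1,P_2,P_3$ are non-zero multiples of $\ell_2\ell_3$, $\ell_1\ell_3$, $\ell_1\ell_2$ for pairwise non-proportional linear forms $\ell_1,\ell_2,\ell_3\in\Z[m,n]$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm_curves}
Let $F\in\Z[x,y,z]$ be homogeneous, irreducible over $\Q$, of degree at least $2$, and not exceptional. Then the family $\cS_F$ of primitive zeros of $F$ in $\N^3$ is essentially finite.
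\end{theorem}

The next two deductions use some elementary facts proved in Section~\ref{sec_prelim}.

\begin{proof}[Proof that Theorem~\ref{thm_forms} implies Theorem~\ref{thm_curves}]
We may assume that $\cS_F$ is infinite. Then $F$ is irreducible over $\C$, since otherwise every rational zero would lie on two distinct conjugate components. Let $d$ be its degree. By Heath-Brown \cite[Theorem~3]{HB02}, an absolutely irreducible ternary form of degree $d$ has $O_{d,\eta}(B^{2/d+\eta})$ primitive zeros of size at most $B$, for every $\eta>0$. If $d\geq3$, this gives $\sum_{\bs\in\cS_F}1/|\bs|<\infty$, and Lemma~\ref{lem_basic} applies.

So let $F$ be a non-degenerate quadratic form, and let $P_1,P_2,P_3$ be the parametrization from Lemma~\ref{lem_conic}. Then $\cS_F\subseteq\cS(P_1,P_2,P_3)$.

Suppose first that some discriminant vanishes, say $D_1=0$. Then $P_1$ is an integer multiple of $\ell^2$ for a linear form $\ell\in\Z[m,n]$. Let $\Delta$ be as in Lemma~\ref{lem_height}. The first coordinate of $\bs(m,n)$ is divisible by the square of $\ell(m,n)/\gcd(\ell(m,n),\Delta)$. Fix $L\in\N$ and discard all multiples of $t^2$ with $t>L$; they form a set of upper density at most $1/L$. The remaining set contains a dilate of $\bs(m,n)$ only if $|\ell(m,n)|\leq L\Delta$. There are $O_L(H)$ such pairs with $|m|,|n|\leq H$, so by Lemma~\ref{lem_height} the sum of $1/|\bs(m,n)|$ over them converges. By Lemma~\ref{lem_basic} they give an essentially finite family. As $L$ is arbitrary, $\cS_F$ is essentially finite.

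Now suppose that all $D_i$ are non-zero. If two of the forms are of type (I) or (II), we apply Theorem~\ref{thm_forms} to them. This suffices, because the ratio of two coordinates determines at most two points of the conic. Otherwise all products $D_iD_j$ are squares. Since $F$ is not exceptional, each $D_i$ is then a square, and so any two of the forms share a zero. No two of them are proportional, and no zero is shared by all three. Hence they are of type (III).
\end{proof}

\begin{proof}[Proof that Theorems~\ref{thm_forms} and~\ref{thm_curves} imply Theorems~\ref{thm_1}--\ref{thm_3}]
Let $F$ be as in Theorem~\ref{thm_2}. Let $\cS$ be the union of the families $\cS_{F'}$ over the irreducible non-linear factors $F'$ of $F$, with $(1,1,1)$ removed. By Theorem~\ref{thm_curves} and Lemma~\ref{lem_basic}, $\cS$ is essentially finite. Part (ii) now follows from Proposition~\ref{prop_free}.

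For part (i), a linear factor whose coefficients sum to zero has non-trivial zeros in every long arithmetic progression, so Szemer\'edi's theorem \cite{Sze75} gives density regularity. If there is no such factor, normalize the linear factors to have integer coefficients and let $q$ exceed the absolute values of their coefficient sums. The set $B=\{n\in\N:n\equiv1\bmod q\}$ contains no zero of any linear factor. Proposition~\ref{prop_free}(i) gives a subset of $B$ of positive lower density with no non-trivial solution of $F=0$.

For Theorem~\ref{thm_1}, take $F=x^2+y^2-2z^2$, so that $Q(N)=r_F(N)$. The limit comes from Theorem~\ref{thm_2}(ii) and the set $A$ from Proposition~\ref{prop_free}(i). The solutions $(k,7k,5k)$ with $\gcd(k,35)=1$ are pairwise disjoint, which shows that $c\leq1-\frac17\cdot\frac{24}{35}<1$.

For Theorem~\ref{thm_3}, we may assume that the conic $ax^2+by^2=cz^2$ has a rational point. In its parametrization, $D_1$ and $D_2$ equal $bc$ and $ac$ up to non-zero rational squares. Moreover $P_1,P_2$ have no common zero, because $(0:0:1)$ is not on the conic. So $P_1,P_2$ are of type (I) or (II), and we apply Proposition~\ref{prop_free}(i) to $\cS(P_1,P_2)\setminus\{(1,1)\}$.
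\end{proof}

The proof of Theorem~\ref{thm_forms} is outlined in Section~\ref{sec_outline}.

\section{Preliminaries}\label{sec_prelim}

The letter $p$ always denotes a prime. Implied constants may depend on the forms $P_i$; any other dependence is indicated.

\subsection{Basic properties of essentially finite families}

\begin{lemma}\label{lem_basic}
Subfamilies and finite unions of essentially finite families are essentially finite. If $\sum_{\bs\in\cS}1/|\bs|<\infty$, then $\cS$ is essentially finite.
\end{lemma}

\begin{proof}
The claim about subfamilies is immediate, and for unions we intersect the corresponding sets $G$. For the last claim, choose a finite $\cS_0\subseteq\cS$ with $\sum_{\bs\in\cS\setminus\cS_0}1/|\bs|\leq\eps$. Let $G$ consist of the integers divisible by no $|\bs|$ with $\bs\in\cS\setminus\cS_0$.
\end{proof}

A set is \emph{$\cS$-free} if it contains no dilate of a member of $\cS$. Let $r_\cS(N)$ be the largest size of an $\cS$-free subset of $[N]$.

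\begin{proposition}\label{prop_free}
Let $\cS$ be essentially finite, with $(1,\ldots,1)\notin\cS$.
\begin{enumerate}
\item[(i)] Every $B\subseteq\N$ with $\ld(B)>0$ has an $\cS$-free subset of positive lower density.
\item[(ii)] For every $\eps>0$, some set of lower density at least $1-\eps$ is a finite union of $\cS$-free sets.
\item[(iii)] The ratio $r_\cS(N)/N$ converges to a positive limit.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $\eps>0$, choose $G$ with $\ld(G)\geq1-\eps$ such that the family $\cS_0$ of members of $\cS$ with a dilate in $G$ is finite. From each member of $\cS_0$ select two unequal coordinates, and let $R\subseteq(1,\infty)$ be the finite set of their ratios.

Color $B\cap G$ in increasing order, giving $x$ the least color not already given to some $x/\rho$ with $\rho\in R$. This uses at most $|R|+1$ colors, and each color class is $\cS$-free. Taking $B=\N$ proves (ii). Every element not of the first color is $\rho$ times a smaller element of the first color, for some $\rho\in R$. So the first class has lower density at least $(\ld(B)-\eps)/(|R|+1)$, which proves (i).

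For (iii), note that
\[
r_{\cS_0}(N)-|[N]\setminus G|\leq r_\cS(N)\leq r_{\cS_0}(N).
\]
Since $\eps$ is arbitrary, convergence follows once we show that $r_{\cS_0}(N)/N$ converges; positivity then follows from (i). We use the standard splitting into smooth and rough parts (cf.~\cite{GSW77,McN15}). Let $W$ be the product of all coordinates of members of $\cS_0$, and let $t_1<t_2<\cdots$ be the natural numbers all of whose prime factors divide $W$. Each natural number is uniquely of the form $ut_i$ with $\gcd(u,W)=1$, and all coordinates of a dilate of a member of $\cS_0$ have the same $u$. Let $h_i$ be the largest size of an $\cS_0$-free subset of $\{t_1,\ldots,t_i\}$, with $h_0=0$. Optimizing separately for each $u$ gives
\[
r_{\cS_0}(N)=\sum_i(h_i-h_{i-1})\,\big|\{u\leq N/t_i:\gcd(u,W)=1\}\big|.
\]
Here $0\leq h_i-h_{i-1}\leq1$ and $\sum_i1/t_i<\infty$. After division by $N$, the sum converges by dominated convergence.
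\end{proof}

\subsection{Preliminaries from multiplicative number theory}

We use the Tur\'an--Kubilius inequality in the following form \cite[Chapter~4]{Ell79}. For real numbers $w_p$ and $N\geq T\geq2$,
\begin{equation}\label{eqn_TK}
\E_{x\in[N]}\bigg|\sum_{p\leq T}w_p\Big(1_{p\mid x}-\frac1p\Big)\bigg|^2\ll\sum_{p\leq T}\frac{w_p^2}{p},
\end{equation}
with an absolute implied constant. We also use Mertens' theorem for Dirichlet characters \cite[Chapter~4]{MV07}. For a non-zero integer $D$ and $T\geq3$,
\begin{equation}\label{eqn_mertens}
\sum_{2<p\leq T}\frac1p\Big(\frac Dp\Big)=
\begin{cases}\log\log T+O_D(1),&\text{if $D$ is a square,}\\ O_D(1),&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Preliminaries from sieve theory}

The next lemma is a weighted form of Brun's pure sieve.

\begin{lemma}\label{lem_sieve}
Let $\mathcal B\subseteq\Z^3$ be a product of three intervals, each containing at least $X$ integers. For each $p\leq T$, let $\beta_p\colon\F_p^3\to[0,1]$ have mean $1-\nu_p$, and put $\Sigma=\sum_{p\leq T}\nu_p$. Then for every even $\lambda\in\N$,
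\[
\E_{v\in\mathcal B}\prod_{p\leq T}\beta_p(v)\leq e^{-\Sigma}+\frac{\Sigma^\lambda}{\lambda!}+\frac{3T^{2\lambda}}{X}.
\]
\end{lemma}

\begin{proof}
For $u=(u_p)_{p\leq T}$ with entries in $[0,1]$, let $e_i(u)$ be the $i$-th elementary symmetric polynomial. The Bonferroni inequalities, applied to independent events of probabilities $u_p$, give
\begin{equation}\label{eqn_bonf}
\sum_{i<\lambda}(-1)^ie_i(u)\leq\prod_{p\leq T}(1-u_p)\leq\sum_{i\leq\lambda}(-1)^ie_i(u).
\end{equation}
Apply the upper bound with $u_p=1-\beta_p(v)$ and average over $v$. Each monomial has the form $\prod_{p\mid q}(1-\beta_p(v))$ for a squarefree $q\leq T^\lambda$. By the Chinese remainder theorem its mean over $(\Z/q\Z)^3$ is $\prod_{p\mid q}\nu_p$. All but a proportion $3q/X$ of $\mathcal B$ is covered by disjoint complete periods, so its mean over $\mathcal B$ differs from this by at most $3q/X$. There are at most $T^\lambda$ monomials. Hence the average in the lemma is at most $\sum_{i\leq\lambda}(-1)^ie_i(\nu)+3T^{2\lambda}/X$. By the lower bound in \eqref{eqn_bonf}, this sum is at most $\prod_p(1-\nu_p)+e_\lambda(\nu)\leq e^{-\Sigma}+\Sigma^\lambda/\lambda!$.
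\end{proof}

\subsection{Preliminaries concerning conics}

\begin{lemma}\label{lem_height}
Suppose that $P_1,\ldots,P_r$ have no common zero in $\mathbf P^1(\C)$. Then there are $\Delta,C\in\N$ such that every admissible $(m,n)$ satisfies
\[
g(m,n)\mid\Delta\qquad\text{and}\qquad|\bs(m,n)|\geq\frac4C\max(|m|,|n|)^2.
\]
\end{lemma}

\begin{proof}
By the Nullstellensatz, the ideal of $\Z[m,n]$ generated by the $P_i$ contains $\Delta m^e$ and $\Delta n^e$ for some $\Delta,e\in\N$. This gives the first claim. The second follows from the first, because $\max_i|P_i|$ is homogeneous of degree $2$ and positive on the unit circle.
\end{proof}

The lemma applies in all three cases of Theorem~\ref{thm_forms}. In case (I), one of the two forms is irreducible, so a common zero would make them proportional and $D_1D_2$ a square.

\begin{lemma}\label{lem_conic}
Let $F\in\Z[x,y,z]$ be a non-degenerate quadratic form with a non-zero rational zero. There are linearly independent binary quadratic forms $P_1,P_2,P_3\in\Z[m,n]$ without a common zero such that $(m:n)\mapsto(P_1:P_2:P_3)$ maps $\mathbf P^1(\Q)$ onto the rational points of the conic $F=0$. Up to non-zero rational squares, $D_1,D_2,D_3$ are the discriminants of $F(0,y,z)$, $F(x,0,z)$, $F(x,y,0)$.
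\end{lemma}

\begin{proof}
Projection from a rational point gives an isomorphism over $\Q$ from $\mathbf P^1$ to the conic, defined by three such forms. It carries the zeros of $P_1$ to the points of the conic on the line $x=0$. So $P_1$ has a double zero exactly when $F(0,y,z)$ does, and otherwise the two forms have the same splitting field. The same holds for $P_2$ and $P_3$.
\end{proof}

\section{Regular and irregular integers}

From now on, $P_1,\ldots,P_r$ are fixed forms of type (I), (II) or (III). We split $\N$ into a small set of integers with unusual prime factors and a large set in which few solutions survive.

\subsection{Statement of the decomposition}

Replace the number $\Delta$ of Lemma~\ref{lem_height} by an even multiple of itself, so that the following holds for every $p\nmid\Delta$. In cases (I) and (II), $p\nmid D_1D_2$, the form $P_i$ has $1+(\frac{D_i}p)$ zeros in $\mathbf P^1(\F_p)$, and $P_1,P_2$ have no common zero there. In case (III), exactly three points of $\mathbf P^1(\F_p)$ are zeros of some $P_i$, and each is a zero of exactly two of the forms. These conditions fail only at finitely many primes.

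To each prime we attach positive weights $\alpha_{p,1},\ldots,\alpha_{p,r}$, and we set
\[
\gamma_p=\prod_{i=1}^r\alpha_{p,i},\qquad
\sigma_p=\sum_{\xi\in\mathbf P^1(\F_p)}\Big(1-\prod_{i:\,P_i(\xi)=0}\alpha_{p,i}\Big).
\]
If $p\mid\Delta$, all weights are $1$. Otherwise they are given by the table below. Its first four rows cover cases (I) and (II), according to the signs of $(\frac{D_1}p)$ and $(\frac{D_2}p)$.
\[
\begin{array}{c|c|c|c|c|c}
 &(\alpha_{p,i})&\sigma_p&\gamma_p&\sigma_p+\log\gamma_p&\sigma_p+1-\gamma_p+\log\gamma_p\\ \hline
(+,+)&(1/2,1/2)&2&1/4&>0.61&>1.36\\
(+,-)&(1/8,8)&7/4&1&1.75&1.75\\
(-,+)&(8,1/8)&7/4&1&1.75&1.75\\
(-,-)&(1,1)&0&1&0&0\\
\text{(III)}&(3/5,3/5,3/5)&48/25&27/125&>0.38&>1.17
\end{array}
\]
Define $\beta_p\colon\F_p^3\to(0,\infty)$ by
\[
\beta_p(k,m,n)=\prod_{i:\,p\mid kP_i(m,n)}\alpha_{p,i}.
\]

\begin{lemma}\label{lem_weights}
The weights have the following properties.
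\begin{enumerate}
\item[(i)] $\beta_p\leq1$ everywhere.
\item[(ii)] For fixed $k\neq0$ in $\F_p$, the mean of $\beta_p$ over $(m,n)\in\F_p^2$ is $1-\sigma_p/p+O(p^{-2})$. Its mean over $\F_p^3$ is $1-(\sigma_p+1-\gamma_p)/p+O(p^{-2})$.
\item[(iii)] For $T\geq3$,
\begin{align}
\sum_{p\leq T}\frac{\sigma_p+\log\gamma_p}{p}&\geq0.38\log\log T-O(1),\label{eqn_weak}\\
\sum_{p\leq T}\frac{\sigma_p+1-\gamma_p+\log\gamma_p}{p}&\geq1.17\log\log T-O(1).\label{eqn_strong}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
If $k=0$ or $(m,n)=(0,0)$, then $\beta_p=\gamma_p\leq1$. Otherwise $\beta_p$ is the product of the weights of the forms vanishing at $(m:n)$. The only weight exceeding $1$ is attached to a form with no zeros in $\mathbf P^1(\F_p)$, which proves (i). Each point of $\mathbf P^1(\F_p)$ corresponds to $p-1$ pairs $(m,n)$, and $k=0$ has probability $1/p$. This gives (ii).

In cases (II) and (III), every $p\nmid\Delta$ belongs to the first or the last row of the table, and (iii) is immediate. In case (I), the second and third rows together have indicator $\frac12\big(1-(\frac{D_1D_2}p)\big)$. By \eqref{eqn_mertens}, their reciprocal sum up to $T$ is $\frac12\log\log T+O(1)$. The first row has indicator $\frac14\big(1+(\frac{D_1}p)\big)\big(1+(\frac{D_2}p)\big)$, so its reciprocal sum is at least $\frac14\log\log T-O(1)$. Since $\frac12\cdot1.75>0.38$ and $\frac12\cdot1.75+\frac14\cdot1.36>1.17$, both inequalities follow.
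\end{proof}

We work at the scales $T_j=\exp(\exp(j^2))$, $j\in\N$, so that $\log\log T_j=j^2$.

\begin{definition}\label{def_regular}
An integer $x$ is \emph{irregular at scale $j$} if $x\geq T_j$ and, for some $i\in[r]$,
\[
\sum_{p\leq T_j}\Big(1_{p\mid x}-\frac1p\Big)\log\alpha_{p,i}<-\frac{j^2}{100}.
\]
Let $G_J$ be the set of natural numbers that are not irregular at any scale $j\geq J$. A triple $(k,m,n)\in\N\times\Z^2$ is \emph{$J$-regular} if $(m,n)$ is admissible and $k\,\bs(m,n)\in G_J^r$.
\end{definition}

\begin{theorem}[Irregular integers are rare]\label{thm_irregular}
For all $J,N\in\N$ we have $|[N]\setminus G_J|\ll N/J$.
\end{theorem}

\begin{theorem}[Regular integers support few solutions]\label{thm_regular}
Let $Z_J(N,Y)$ be the number of $J$-regular triples with $\max(|m|,|n|)>Y$ and $k\,|\bs(m,n)|\leq N$. If $Y$ is sufficiently large in terms of $J$, then
\[
\limsup_{N\to\infty}\frac{Z_J(N,Y)}{N}\ll(\log Y)^{-1/10}.
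\]
\end{theorem}

\subsection{Outlining the proof of Theorem~\ref{thm_forms}}\label{sec_outline}

The case relevant to Problem~\ref{prob_1} shows what the weights measure. Up to signs and a bounded common factor, an outer term and the middle term of a progression of squares are the squares of
\[
x=k(m^2+2mn-n^2)\qquad\text{and}\qquad z=k(m^2+n^2).
\]
For coprime $m,n$, a prime $p\equiv5\bmod8$ can divide the second form but not the first. For $p\equiv7\bmod8$ the roles are reversed. If $x$ and $z$ both have the normal number of prime factors in each class, the two forms must therefore have unusually few prime factors in these classes. Without any restriction, each dyadic range $\max(|m|,|n|)\approx H$ contributes about $N$ solutions in $[N]$. We show that regularity saves a power of the logarithm with exponent greater than $1$, which is summable over the dyadic ranges.

\begin{proof}[Proof of Theorem~\ref{thm_forms} assuming Theorems~\ref{thm_irregular} and~\ref{thm_regular}]
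Fix $\eps>0$. Choose $J$ with $\ld(G_J)\geq1-\eps/2$, and then $Y$ with $\limsup_N Z_J(N,Y)/N\leq\eps/2$. Let $E$ be the set of all numbers $k\,|\bs(m,n)|$ with $(k,m,n)$ a $J$-regular triple and $\max(|m|,|n|)>Y$. Then $|E\cap[N]|\leq Z_J(N,Y)$, so $G=G_J\setminus E$ satisfies $\ld(G)\geq1-\eps$.

If $k\,\bs(m,n)\in G^r$, then $(k,m,n)$ is $J$-regular and the largest coordinate of $k\,\bs(m,n)$ is not in $E$. Hence $\max(|m|,|n|)\leq Y$, which leaves finitely many vectors $\bs(m,n)$.
\end{proof}

\section{Controlling the irregular integers}

\begin{proof}[Proof of Theorem~\ref{thm_irregular}]
If $N<T_j$, no element of $[N]$ is irregular at scale $j$. If $N\geq T_j$, apply \eqref{eqn_TK} with $T=T_j$ and $w_p=\log\alpha_{p,i}$. Since $|w_p|\leq\log8$, the right-hand side is $O(j^2)$. By Chebyshev's inequality, the proportion of elements of $[N]$ that are irregular at scale $j$ is $O(j^2/j^4)=O(j^{-2})$, uniformly in $N$. Summing over $j\geq J$ completes the proof.
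\end{proof}

\section{Controlling the regular integers}

\subsection{A majorant for regular triples}

Let $(k,m,n)$ be $J$-regular and write $k\,\bs(m,n)=(x_1,\ldots,x_r)$. Since $g(m,n)\mid\Delta$, a prime $p\nmid\Delta$ divides $x_i$ exactly when it divides $kP_i(m,n)$. The remaining primes have weight $1$. Therefore
\[
\sum_{p\leq T_j}\log\beta_p(k,m,n)=\sum_{i=1}^r\sum_{p\leq T_j}1_{p\mid x_i}\log\alpha_{p,i}.
\]
Suppose that $j\geq J$ and that $x_i\geq T_j$ for all $i$. By Definition~\ref{def_regular} and since $r\leq3$, the right-hand side is at least $\sum_{p\leq T_j}(\log\gamma_p)/p-0.03j^2$. In other words,
\begin{equation}\label{eqn_majorant}
1\leq\exp\Big(0.03j^2-\sum_{p\leq T_j}\frac{\log\gamma_p}{p}\Big)\prod_{p\leq T_j}\beta_p(k,m,n).
\end{equation}
We average this inequality in two ways, depending on whether the range of $k$ is long or short.

\begin{proposition}\label{prop_long}
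Let $H,K\in\N$, and suppose that $X=\min(H,K)$ is sufficiently large in terms of $J$. Then the proportion of $J$-regular triples in $\mathcal B=[K]\times\{-H,\ldots,H\}^2$ is $O((\log X)^{-1.1})$.
\end{proposition}

\begin{proof}
Define $j$ by $(j+1)^2\leq\log\log X<(j+2)^2$. As $X$ is large, so is $j$, and we may assume that $j\geq J$. Put $\lambda=40j^2$. Since $\log X\geq e^{2j+1}\log T_j$, we have
\begin{equation}\label{eqn_level}
T_j^{2\lambda}\leq X^{1/2}.
\end{equation}

Apply Lemma~\ref{lem_sieve} with $T=T_j$, which is allowed by Lemma~\ref{lem_weights}(i). By Lemma~\ref{lem_weights}(ii),
\[
\Sigma=\sum_{p\leq T_j}\frac{\sigma_p+1-\gamma_p}{p}+O(1).
\]
The table gives $\sigma_p+1-\gamma_p\leq3$, so $\Sigma\leq4j^2$ for large $j$. Hence
\[
\frac{\Sigma^\lambda}{\lambda!}\leq\Big(\frac{e\Sigma}{\lambda}\Big)^\lambda\leq\Big(\frac e{10}\Big)^\lambda\leq e^{-\lambda}\leq e^{-\Sigma}.
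\]
By \eqref{eqn_level}, we also have $3T_j^{2\lambda}/X\leq3X^{-1/2}\leq e^{-\Sigma}$ for large $j$. So the mean of $\prod_{p\leq T_j}\beta_p$ over $\mathcal B$ is at most $3e^{-\Sigma}$.

The triples with $k\leq X^{1/2}$ make up a proportion at most $X^{-1/2}$ of $\mathcal B$. Any other $J$-regular triple has $x_i\geq k>X^{1/2}\geq T_j$ for all $i$, and so satisfies \eqref{eqn_majorant}. By \eqref{eqn_strong}, the proportion of these triples is
\[
\ll\exp\Big(0.03j^2-\sum_{p\leq T_j}\frac{\sigma_p+1-\gamma_p+\log\gamma_p}{p}\Big)\ll e^{-1.14j^2}.
\]
For large $j$ we have $1.14j^2\geq1.1(j+2)^2>1.1\log\log X$, and the claim follows.
\end{proof}

\begin{proposition}\label{prop_short}
Fix $J,k\in\N$. The number of pairs $(m,n)\in\{-H,\ldots,H\}^2$ for which $(k,m,n)$ is $J$-regular is $o(H^2)$ as $H\to\infty$.
\end{proposition}

\begin{proof}
Fix $j\geq J$. If some coordinate of $k\,\bs(m,n)$ is smaller than $T_j$, then $|P_i(m,n)|\leq\Delta T_j$ for some $i$. Each equation $P_i(m,n)=t$ has $O(H)$ solutions in the square, so there are $O_j(H)$ such pairs. All other pairs that we count satisfy \eqref{eqn_majorant}.

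The function $(m,n)\mapsto\prod_{p\leq T_j}\beta_p(k,m,n)$ is periodic. As $H\to\infty$, its mean over the square tends to the product of the means of its factors. We estimate these by Lemma~\ref{lem_weights}(ii) when $p\nmid k$, and by $1$ when $p\mid k$. Together with \eqref{eqn_weak}, this shows that the limit superior of the proportion in question is
\[
\ll_k\exp\Big(0.03j^2-\sum_{p\leq T_j}\frac{\sigma_p+\log\gamma_p}{p}\Big)\ll e^{-0.35j^2}.
\]
Now let $j\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_regular}}

\begin{proof}
Group the triples counted by $Z_J(N,Y)$ according to the power of two $H$ with $H/2<\max(|m|,|n|)\leq H$. Note that $H>Y$. By Lemma~\ref{lem_height}, a triple in this group satisfies $k\leq CN/H^2$, so we need only consider $H^2\leq CN$. Let $K=K(H)$ be the least power of two with $K\geq CN/H^2$. Distinct values of $H$ give distinct values of $K$, and $KH^2\leq2CN$. The group lies in the box $[K]\times\{-H,\ldots,H\}^2$, which has $O(N)$ elements.

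If $K>Y$, then Proposition~\ref{prop_long} bounds the size of the group by
\[
O\big(N(\log H)^{-1.1}+N(\log K)^{-1.1}\big).
\]
Both $H$ and $K$ run over distinct powers of two exceeding $Y$. These groups therefore contribute $O(N(\log Y)^{-1/10})$ in total.

There are at most $1+\log_2Y$ groups with $K\leq Y$. In each of them we have $k\leq Y$ and $CN/Y\leq H^2\leq CN$. For fixed $J$ and $Y$, Proposition~\ref{prop_short} shows that they contribute $o(N)$ as $N\to\infty$. Adding the two contributions proves the theorem.
\end{proof}

\section{Open questions}

Our method does not apply to irreducible forms with a common splitting field. In that case half of all primes divide none of the forms, and the remaining primes do not bring the constant in \eqref{eqn_strong} above $1$. The simplest instance concerns the two outer terms of a progression of squares.

\begin{question}
Does every set of positive upper density contain distinct $x,y$ such that $(x^2+y^2)/2$ is a square?
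\end{question}

The same obstacle is the reason for excluding exceptional forms from Theorem~\ref{thm_2}.

\begin{question}
Is any exceptional form density regular? An example vanishing at $(1,1,1)$ is
\[
(y-z)^2-4(y+z-2x)(4x-y-z),
\]
for which the common splitting field is $\Q(i)$.
\end{question}

Among diagonal quadratic equations whose coefficients sum to zero, Theorem~\ref{thm_2} treats three variables and \cite{BP17} treats five or more.

\begin{question}
Does every set of positive upper density contain a non-constant solution of $x^2+y^2+z^2=3w^2$?
\end{question}

Finally, we have not determined the constant $c$ in Theorem~\ref{thm_1}, and our results do not decide whether $x^2+y^2=2z^2$ is partition regular. Theorem~\ref{thm_2}(ii) shows that for every $\eps>0$, some finite coloring has all its monochromatic non-trivial solutions inside a set of upper density at most $\eps$.

\end{document}
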